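\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{{\rm cf}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\lh}{{\rm lh}}
\newcommand{\st}{{\rm st}}
\newcommand{\pcf}{{\rm pcf}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Then}{{\underline{Then}}}
\newcommand{\pf}{\par\noindent\emph{Proof}.\newline}
\newcommand{\qedref}[1]{\par\hfill$\square_{\ref{#1}}$\par\medskip}

\title{The ultrafilter number for accessible cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the ultrafilter number $\mathfrak{u}_\kappa$ and the covering numbers determine $2^\kappa$, for every $\kappa\geq\aleph_2$ which is neither weakly inaccessible nor the successor of a weakly inaccessible. In particular $\mathfrak{u}_{\aleph_n}\geq\min\{2^{\aleph_n},\aleph_\omega\}$ for $2\leq n<\omega$, and $\mathfrak{u}_\kappa=\kappa^+<2^\kappa$ requires large cardinals at every such $\kappa$.
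\end{abstract}

\maketitle

\section{Introduction}

The ultrafilter number $\uu_\kappa$ measures how many sets are needed to generate a uniform ultrafilter on $\kappa$. It lies between $\kappa^+$ and $2^\kappa$, and the basic problem is to find the cardinals at which it can be separated from $2^\kappa$. Kunen separated them at $\aleph_0$, and asked about $\aleph_1$. The same question for other cardinals is called Kunen's problem at $\kappa$ in \cite{BMS}.

The published positive answers above $\aleph_1$ are of three kinds. If $\kappa$ is supercompact, one can force $\uu_\kappa=\kappa^+$ with $2^\kappa$ large, see \cite{BFFM}. Garti and Shelah \cite{GS} obtained this configuration at a singular strong limit cardinal, using pcf theory; for $\aleph_\omega$ see \cite{GGS}. Raghavan and Shelah \cite{RS} obtained $\uu_{\aleph_{\omega+1}}<2^{\aleph_{\omega+1}}$ by a method which bounds $\uu_\kappa$ by a singular cardinal of small cofinality. The case of successors of regular cardinals is raised in \cite{BMS} and \cite{HS}. (The preprint \cite{Pre} announces an application of the method of \cite{RS} to $\aleph_n$ for $n\geq3$. We neither use nor contradict it.) As for lower bounds, $\uu_\kappa\geq\mathfrak{d}_\kappa$ for regular $\kappa>\beth_\omega$ by \cite{RS2}, and inequalities between the ultrafilter numbers of different cardinals are proved in \cite{Us}.

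We show that at most cardinals there is a ZFC obstruction to a small ultrafilter number. Suppose that $\kappa\geq\aleph_2$ is neither weakly inaccessible nor the successor of a weakly inaccessible. Theorem \ref{mt} gives the formula
$$
2^\kappa=\min\{\theta\geq\uu_\kappa:\ \cf([\theta]^\sigma,\subseteq)\leq\theta\text{ for every infinite }\sigma\leq\kappa\}.
$$
Nothing is assumed about cardinal arithmetic below $\kappa$, and the main case is the one in which $2^{\aleph_0}$ is large. Thus $\uu_{\aleph_2}=\aleph_3$ implies $2^{\aleph_2}=\aleph_3$. Likewise $\uu_{\aleph_\omega}=\aleph_{\omega+1}$ implies $2^{\aleph_\omega}<\aleph_{\omega_4}$, whether or not $\aleph_\omega$ is a strong limit.

The covering numbers cannot be dropped from the formula, since they account for the whole gap between $\uu_\kappa$ and $2^\kappa$ in the models of \cite{GS} and \cite{RS}. We do not know whether they can be dropped for $\kappa=\aleph_2$. The formula does not cover $\kappa=\aleph_1$.

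The proof of the main theorem uses one result of pcf theory, due to Shelah (see \cite[Chapter II]{Sh} or \cite{AM}):

\begin{theorem}
\label{scale} Existence of scales. \newline
Let $\rho$ be singular and $\tau=\cf(\rho)$. \newline
\Then\ there are an increasing sequence $\langle\rho_n:n<\tau\rangle$ of regular cardinals with limit $\rho$ and a sequence $\langle f_\eta:\eta<\rho^+\rangle$ which is increasing and cofinal in $\prod_{n<\tau}\rho_n$ modulo bounded subsets of $\tau$.
\end{theorem}

\qedref{scale}

\begin{remark}
\label{idea}
Here is the plan for $\kappa=\aleph_2$. Suppose that an elementary submodel $M$ of size less than $2^{\aleph_0}$ includes a base of the ultrafilter. Choose an $\omega_2$-sequence of reals, none of which is computed from the preceding ones by a function in $M$. We study functions in $M$ which read the preceding reals and output a closed set containing the next one. They show first that the ultrafilter is regular. Regularity then lets us shrink the closed sets at almost all coordinates at once. After $\omega_1$ steps, some coordinate carries a strictly decreasing $\omega_1$-sequence of closed sets of reals, which is absurd.

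Several ingredients come from earlier work. Predictors are taken from Blass \cite{Bl}, and the device of keeping only the hypotheses which fit the past appears in Hardin and Taylor \cite{HT}. The division into cases in Claim \ref{predict} is modelled on Ketonen's theorem that an ultrafilter on $\omega$ with fewer than $\mathfrak{d}$ generators is a P-point \cite{Ke}. The singular case of Lemma \ref{colour} uses Shelah's colouring from a scale \cite{Sh}. Stage A of Claim \ref{succ} combines arguments of Benda and Ketonen \cite{BK} and Kanamori \cite{Ka}. A similar barrier above $\aleph_1$ is known for chains modulo finite sets, see \cite{Sh2} and \cite{In}.
\end{remark}

We fix some notation. An ultrafilter on $\kappa$ is uniform if all its members have size $\kappa$. The character $\ch(U)$ is the least size of a family $\mathcal{B}\subseteq U$ such that every member of $U$ includes a member of $\mathcal{B}$. An ultrafilter $U$ on a set $I$ is $(\sigma,\mu)$-regular if there are sets $a_j\in[\mu]^{<\sigma}$, for $j\in I$, such that $\{j:\zeta\in a_j\}\in U$ for every $\zeta<\mu$. We call $\langle a_j:j\in I\rangle$ a witness. The phrase ``for almost all $j$'' refers to $U$.

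We write $\cf([\theta]^\sigma)$ for the least size of a family of subsets of $\theta$ of size $\sigma$ which is cofinal under inclusion. The length of a sequence $s$ is $\lh(s)$. If the sequences $s,t$ differ somewhere on their common domain, then $\Delta(s,t)$ is the first such place.

\section{Forecasts}

\begin{definition}
\label{defu} The ultrafilter number and covering cardinals. \newline
Let $\kappa$ be an infinite cardinal.
\begin{enumerate}
\item [$(\aleph)$] $\uu_\kappa$ is the least size of a subfamily $\mathcal{A}$ of a uniform ultrafilter $U$ on $\kappa$, such that each $B\in U$ satisfies $|A\setminus B|<\kappa$ for some $A\in\mathcal{A}$.
\item [$(\beth)$] A cardinal $\theta>\kappa$ is $\kappa$-covering if $\cf([\theta]^\sigma)\leq\theta$ for every infinite $\sigma\leq\kappa$.
\item [$(\gimel)$] $\kappa$ is exceptional if $\kappa\in\{\nu,\nu^+\}$, where $\nu$ is $\aleph_0$ or weakly inaccessible.
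\end{enumerate}
\end{definition}

Clause $(\aleph)$ is the definition of \cite{GS}, and $\uu_\kappa>\kappa$ by Claim 2.2 there. Other authors use the least character of a uniform ultrafilter instead. That number is at least $\uu_\kappa$, so our results hold for it as well. Notice that $2^\kappa$ is $\kappa$-covering, and that $\aleph_m$ is $\aleph_n$-covering for $n<m<\omega$.

\begin{lemma}
\label{setup} The tree and the model. \newline
Suppose that $\theta$ is $\kappa$-covering and $\theta<2^\kappa$. Let $\nu\leq\kappa$ be the least cardinal with $2^\nu>\theta$. \Then:
\begin{enumerate}
\item [$(\alpha)$] $\nu$ is regular, and there is a tree $T\subseteq{}^{<\nu}2$ of size $\nu$ such that the set $[T]=\{y\in{}^\nu2:(\forall\xi<\nu)\,y\restriction\xi\in T\}$ has more than $\theta$ members.
\item [$(\beta)$] For every large enough regular $\Upsilon$ and every $p\in\mathcal{H}(\Upsilon)$ there is $M\prec\mathcal{H}(\Upsilon)$ of size $\theta$, with $p,T\in M$ and $\theta+1\subseteq M$, which has the following covering property. If $\aleph_0\leq\sigma\leq\kappa$, then every subset of $M$ of size at most $\sigma$ is included in a member of $M$ of size $\sigma$.
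\end{enumerate}
\end{lemma}

\pf
$(\alpha)$ By minimality $|{}^{<\nu}2|\leq\theta$. Let $\tau=\cf(\nu)$, and let $C$ be a cofinal subset of $\nu$ of size $\tau$. There is a cofinal family in $[{}^{<\nu}2]^\tau$ of size at most $\theta$. As $2^\nu>\theta$, some member $S$ of this family includes $\{y\restriction\xi:\xi\in C\}$ for more than $\theta$ many $y\in{}^\nu2$. Each such $y$ is determined by a subset of $S$. Hence $2^\tau>\theta$, so $\tau=\nu$. Let $T$ be the closure of $S$ under initial segments.

$(\beta)$ Let $M$ be the union of an increasing chain $\langle M_i:i<\kappa^+\rangle$ of elementary submodels of size $\theta$, with $p,T\in M_0$, $\theta+1\subseteq M_0$ and $M_i\in M_{i+1}$. A subset of $M$ of size at most $\sigma$ lies in some $M_i$. Some cofinal subfamily of $[M_i]^\sigma$ of size at most $\theta$ belongs to $M_{i+1}$, and is therefore included in $M_{i+1}$.

\qedref{setup}

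In this section and the next, $\kappa,\theta,\nu,T$ and $M$ are as in Lemma \ref{setup}. Every member of $M$ of size at most $\theta$ is a subset of $M$. In particular:
\begin{enumerate}
\item [$(\oplus)$] If $U\in M$ is an ultrafilter and $\ch(U)\leq\theta$, then every member of $U$ includes a member of $U\cap M$.
\end{enumerate}

For $t\in T$ let $[t]=\{y\in[T]:t\subseteq y\}$. A subset of $[T]$ is closed if its complement is a union of such cones. Since there are only $\nu$ cones, there is no strictly decreasing $\nu^+$-sequence of closed sets. If $F\subseteq[T]$ has at least two points, let $\st(F)<\nu$ be the first place at which two members of $F$ differ. Shrinking $F$ cannot decrease $\st(F)$.

Let $\lambda\leq\kappa$ be an infinite cardinal. Call a sequence $x=\langle x_\alpha:\alpha<\lambda\rangle$ of members of $[T]$ \emph{independent} if there are no $\alpha<\lambda$ and no function $P\in M$ with $x_\alpha=P(x\restriction\alpha)$. Such a sequence can be chosen by recursion, since at most $\theta$ values are forbidden at each step.

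\begin{definition}
\label{deff} Forecasts. \newline
Fix an independent sequence $x$ of length $\lambda$.
\begin{enumerate}
\item [$(\aleph)$] A forecast is a function $K\in M$ from ${}^{<\lambda}[T]$ to the closed subsets of $[T]$. We write $K_\alpha$ for $K(x\restriction\alpha)$.
\item [$(\beth)$] $K$ errs at $\alpha$ if $x_\alpha\notin K_\alpha$. It is true if it never errs.
\item [$(\gimel)$] $K$ fits $s\in{}^{<\lambda}[T]$ if $s(\beta)\in K(s\restriction\beta)$ for every $\beta<\lh(s)$.
\end{enumerate}
\end{definition}

If $K$ does not err at $\alpha$, then $K_\alpha$ has at least two points. Otherwise a function in $M$ would compute $x_\alpha$ from $x\restriction\alpha$.

The model $M$ need not know which forecasts are true. Nevertheless, true forecasts can be combined.

\begin{lemma}
\label{merge} Merging forecasts.
\begin{enumerate}
\item [$(\alpha)$] Let $\mathcal{E}\in M$ be a set of forecasts. There is a forecast $K^{\mathcal{E}}$ such that $K^{\mathcal{E}}_\alpha\subseteq K_\alpha$ for every true $K\in\mathcal{E}$ and every $\alpha$, and such that $K^{\mathcal{E}}$ errs at $\alpha$ only if some member of $\mathcal{E}$ makes its first error at $\alpha$.
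\item [$(\beta)$] Let $\aleph_0\leq\sigma\leq\kappa$, and let $\mathcal{K}$ be any set of at most $\sigma$ true forecasts. There are a true forecast $L$ and a set $E$ of size at most $\sigma$ such that $L_\alpha\subseteq K_\alpha$ for all $K\in\mathcal{K}$ and $\alpha\in\lambda\setminus E$.
\end{enumerate}
\end{lemma}

\pf
$(\alpha)$ Set
$$
K^{\mathcal{E}}(s)=\bigcap\{K(s):K\in\mathcal{E}\text{ and }K\text{ fits }s\},
$$
where the empty intersection is $[T]$. This function belongs to $M$. A true forecast fits every $x\restriction\alpha$. A forecast which fits $x\restriction\alpha$ and errs at $\alpha$ makes its first error there.

$(\beta)$ Cover $\mathcal{K}$ by a set $\mathcal{E}\in M$ of size at most $\sigma$. Then $\mathcal{E}\subseteq M$, and we may assume that $\mathcal{E}$ consists of forecasts. Cover the set of first errors of members of $\mathcal{E}$ by some $E\in M$ of size $\sigma$. Let $L(s)=[T]$ if $\lh(s)\in E$, and $L(s)=K^{\mathcal{E}}(s)$ otherwise.

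\qedref{merge}

We apply this lemma twice. In the first application, an ultrafilter improves a forecast by one bit on a large set of coordinates.

\begin{claim}
\label{reg} Small character implies regularity. \newline
Suppose that $U\in M$ is a uniform ultrafilter on $\kappa$, $\ch(U)\leq\theta$, and $\mu$ is a cardinal with $\nu<\mu\leq\kappa$. \newline
\Then\ $U$ is $(\nu,\mu)$-regular.
\end{claim}

\pf
Fix an independent sequence $x$ of length $\kappa$. By recursion on $i<\mu$ we choose true forecasts $K^i,L^i$ and sets $E_i,X_i$.

By Lemma \ref{merge}$(\beta)$ there are a true $K^i$ and a set $E_i$ of size less than $\mu$ such that $K^i_\alpha\subseteq L^h_\alpha$ whenever $h<i$ and $\alpha\notin E_i$. Put $\xi^i_\alpha=\st(K^i_\alpha)$. By $(\oplus)$ there are $X_i\in U\cap M$ and $\varepsilon_i<2$ such that $x_\alpha(\xi^i_\alpha)=\varepsilon_i$ for every $\alpha\in X_i$. If $\lh(s)\in X_i$ and $K^i(s)$ has at least two points, let
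$$
L^i(s)=\{y\in K^i(s):y(\st(K^i(s)))=\varepsilon_i\}.
$$
Otherwise let $L^i(s)=K^i(s)$. Then $L^i$ is a true forecast, and $\st(L^i_\alpha)>\xi^i_\alpha$ for $\alpha\in X_i$. Consequently:
\begin{enumerate}
\item [$(*)$] If $h<i$ and $\alpha\in X_h\setminus E_i$, then $\xi^h_\alpha<\xi^i_\alpha$.
\end{enumerate}

By the covering property there is a list $\langle N^\zeta:\zeta<\mu\rangle\in M$ of forecasts in which every $K^i$ appears, say $K^i=N^{\zeta_i}$. For $\alpha<\kappa$ let $\delta(\alpha)$ be the least $\zeta$ such that $N^\zeta$ makes its first error at $\alpha$, and let $\delta(\alpha)=\mu$ if there is no such $\zeta$. A forecast has at most one first error, so fewer than $\mu$ ordinals $\alpha$ satisfy $\delta(\alpha)\leq\zeta_i$. As $U$ is uniform,
$$
Y_i=\{\alpha\in X_i\setminus E_i:\delta(\alpha)>\zeta_i\}\in U.
$$

It remains to see that $a_\alpha=\{i<\mu:\alpha\in Y_i\}$ has size less than $\nu$ for each $\alpha<\kappa$. The set $\mathcal{E}=\{N^\zeta:\zeta<\delta(\alpha)\}$ belongs to $M$, and none of its members makes its first error at $\alpha$. So $K^{\mathcal{E}}$ does not err at $\alpha$, and $\xi=\st(K^{\mathcal{E}}_\alpha)<\nu$ is defined. If $i\in a_\alpha$ then $K^i\in\mathcal{E}$, hence $K^{\mathcal{E}}_\alpha\subseteq K^i_\alpha$ and $\xi^i_\alpha\leq\xi$. By $(*)$, the map $i\mapsto\xi^i_\alpha$ is an injection of $a_\alpha$ into $\xi+1$.

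\qedref{reg}

\begin{definition}
\label{defp} Predictable functions. \newline
A function $f:\mu\rightarrow\nu$ is predictable if there is $P:{}^{<\mu}\nu\rightarrow\nu$ in $M$ such that $f(\alpha)\leq P(f\restriction\alpha)$ for all sufficiently large $\alpha<\mu$.
\end{definition}

The second application is the place where two cardinals above $\nu$ are needed.

\begin{claim}
\label{evade} An unpredictable function. \newline
Suppose that $\mu=\nu^{++}\leq\kappa$. \newline
\Then\ some $f:\mu\rightarrow\nu$ is not predictable.
\end{claim}

\pf
Assume that every such function is predictable, and fix an independent sequence $x$ of length $\mu$. We first prove:
\begin{enumerate}
\item [$(*)$] For every true forecast $K$ there is a true forecast $L$ such that $L_\alpha\subsetneq K_\alpha$ for all sufficiently large $\alpha<\mu$.
\end{enumerate}
Choose in $M$ a function $z:{}^{<\mu}[T]\rightarrow[T]$ such that $z(s)\in K(s)$ whenever $K(s)\neq\emptyset$. For $s\in{}^{\leq\mu}[T]$ define $f_s:\lh(s)\rightarrow\nu$ by
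$$
f_s(\beta)=\Delta(s(\beta),z(s\restriction\beta)),
$$
with value $0$ if these two branches are equal. The map $s\mapsto f_s$ belongs to $M$, and $f_x\restriction\alpha=f_{x\restriction\alpha}$. Choose $P\in M$ and $\alpha_0<\mu$ such that $f_x(\alpha)\leq P(f_x\restriction\alpha)$ for all $\alpha\geq\alpha_0$. For $\lh(s)\geq\alpha_0$ put
$$
L(s)=K(s)\setminus[\,z(s)\restriction(P(f_s)+1)\,],
$$
and for shorter $s$ put $L(s)=K(s)$. This is a forecast.

Let $\alpha\geq\alpha_0$. By independence $x_\alpha\neq z(x\restriction\alpha)$, so these branches differ at $f_x(\alpha)\leq P(f_{x\restriction\alpha})$. Hence $x_\alpha\in L_\alpha$. On the other hand $z(x\restriction\alpha)\in K_\alpha\setminus L_\alpha$. This proves $(*)$.

Now choose true forecasts $K^i$ by recursion on $i<\nu^+$. At step $i$ merge the earlier ones by Lemma \ref{merge}$(\beta)$, and apply $(*)$ to the result. For $h<i<\nu^+$ we get $K^i_\alpha\subsetneq K^h_\alpha$ for all sufficiently large $\alpha<\mu$. There are $\nu^+$ pairs $h<i$, so a single $\alpha<\nu^{++}$ works for all of them. Then $\langle K^i_\alpha:i<\nu^+\rangle$ is a strictly decreasing sequence of closed subsets of $[T]$, a contradiction.

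\qedref{evade}

\section{Regular ultrafilters}

Our next task is to extract predictions from a regular ultrafilter. An ultrafilter only decides two-valued functions, so we need a suitable system of colourings.

\begin{lemma}
\label{colour} Colourings which split every large set. \newline
Suppose that $\rho$ is an infinite cardinal, $\mu=\rho^+$, and $U$ is a $(\rho,\mu)$-regular ultrafilter on $I$. \newline
\Then\ there are $c_j:\mu\rightarrow2$, for $j\in I$, with the following property. For every $Z\in[\mu]^\mu$ there is $\delta<\mu$ such that, for almost all $j$, the function $c_j$ takes each of its two values $\rho$ times on $Z\cap\delta$.
\end{lemma}

\pf
Fix a witness $\langle a_j:j\in I\rangle$.

\emph{Case 1}: $\rho$ is regular.

Choose distinct $r_\eta\in{}^\rho2$ for $\eta<\mu$. Partition $\{\delta<\mu:\cf(\delta)=\rho\}$ into stationary sets $S_t$, for $t<\rho$. If the least member of $a_j$ above $\eta$ exists and belongs to $S_t$, let $c_j(\eta)=r_\eta(t)$. Otherwise let $c_j(\eta)=0$.

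Given $Z$, there is $t<\rho$ such that both sets $Z_\varepsilon=\{\eta\in Z:r_\eta(t)=\varepsilon\}$ have size $\mu$. Indeed, otherwise $r_\eta$ would be the same for all but $\rho$ members of $Z$. Let $\delta\in S_t$ be a limit point of both $Z_0$ and $Z_1$. Almost all $j$ satisfy $\delta\in a_j$. For such $j$ the set $a_j\cap\delta$ is bounded in $\delta$, so $c_j(\eta)=r_\eta(t)$ for all large enough $\eta<\delta$. Hence each value is taken on a subset of $Z$ which is cofinal in $\delta$.

\emph{Case 2}: $\rho$ is singular.

Take $\langle\rho_n:n<\tau\rangle$ and $\langle f_\eta:\eta<\mu\rangle$ from Theorem \ref{scale}. Passing to a cofinal set of coordinates, we may assume that $\rho_m>\tau+\sup_{n<m}\rho_n$ for every $m<\tau$. Let $\gamma_j=\sup(a_j)<\mu$. If there is a largest $n<\tau$ with $f_\eta(n)\geq f_{\gamma_j}(n)$, let $c_j(\eta)$ be the parity of this ordinal. Otherwise let $c_j(\eta)=0$.

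Given $Z$, the functions $f_\eta$ with $\eta\in Z$ are cofinal in the product modulo bounded sets. So there is $n_0$ such that $\{f_\eta(n):\eta\in Z\}$ is unbounded in $\rho_n$ for every $n\geq n_0$. For such $n$ choose $Z_n\subseteq Z$ of size $\rho_n$ on which $\eta\mapsto f_\eta(n)$ is one-to-one. Let $\delta<\mu$ be above all the sets $Z_n$, and define
$$
g(m)=\sup\{f_\eta(m):\eta\in Z_n,\ n_0\leq n<m\}<\rho_m.
$$
For almost all $j$ there is $n_1\geq n_0$ such that $g(m)<f_{\gamma_j}(m)$ for every $m\geq n_1$. Fix such $j$ and let $n\geq n_1$. There are $\rho_n$ many $\eta\in Z_n$ with $f_\eta(n)\geq f_{\gamma_j}(n)$, and for each of them $n$ is the largest such coordinate. Both parities occur cofinally in $\tau$, so each value is taken $\rho$ times on $Z\cap\delta$.

\qedref{colour}

\begin{claim}
\label{predict} Regularity implies predictability. \newline
Suppose that $\mu=\nu^{++}\leq\kappa$, and $U\in M$ is a $(\nu,\mu)$-regular ultrafilter on $I$ with $\ch(U)\leq\theta$. \newline
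\Then\ every $f:\mu\rightarrow\nu$ is predictable.
\end{claim}

\pf
Fix a witness $\langle a_j:j\in I\rangle\in M$. Since $\nu$ is regular, $[\nu^+]^{<\nu}$ has a cofinal subfamily $\mathcal{B}\in M$ of size $\nu^+$. Choose $h:I\rightarrow\mathcal{B}$ in $M$ such that $a_j\cap\nu^+\subseteq h(j)$ for every $j$. Let $f:\mu\rightarrow\nu$ be given.

\emph{Case 1}: For every $m:I\rightarrow\nu$ there is $F:\mathcal{B}\rightarrow\nu$ such that $m(j)\leq F(h(j))$ for almost all $j$.

Apply this to $m(j)=\sup f[a_j]$. By $(\oplus)$ the inequality holds on some $X\in U\cap M$. Every $\alpha<\mu$ belongs to $a_j$ for some $j\in X$. So there is $\pi:\mu\rightarrow\mathcal{B}$ in $M$ such that, for every $\alpha$, we have $\pi(\alpha)=h(j)$ for some $j\in X$ with $\alpha\in a_j$. It follows that $f(\alpha)\leq F(\pi(\alpha))$. Define $P\in M$ by
$$
P(s)=\sup\{s(\beta):\beta<\lh(s),\ \pi(\beta)=\pi(\lh(s))\}
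$$
if this ordinal is less than $\nu$, and $P(s)=0$ otherwise. For $s=f\restriction\alpha$ the supremum is at most $F(\pi(\alpha))$, so the first clause applies.

The pair $(\pi(\alpha),f(\alpha))$ takes at most $\nu^+$ values. Hence for every sufficiently large $\alpha<\mu$ it has already occurred at some $\beta<\alpha$, and then $f(\alpha)\leq P(f\restriction\alpha)$.

\emph{Case 2}: There is $m:I\rightarrow\nu$ such that, for every $F:\mathcal{B}\rightarrow\nu$, we have $F(h(j))<m(j)$ for almost all $j$.

By elementarity we may take $m\in M$. We observe that every $e:\nu^+\rightarrow\nu$ is bounded everywhere by a function $g:\nu^+\rightarrow\nu$ in $M$. Indeed, let $F(b)=\sup e[b]$, and choose $X'\in U\cap M$ on which $F(h(j))<m(j)$. Then
$$
g(\beta)=\min\{m(j):j\in X',\ \beta\in h(j)\}
$$
is as required.

Each $\delta<\mu$ has an injection into $\nu^+$ which lies in $M$. So for each $\delta<\mu$ some member of ${}^\mu\nu\cap M$ bounds $f$ on $\delta$. By the covering property, such bounds for all $\delta$ appear in one list $\langle g_\zeta:\zeta<\mu\rangle\in M$ of functions from $\mu$ to $\nu$. Put
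$$
G_j(\eta)=\sup\{g_\zeta(\eta):\zeta\in a_j\}<\nu.
$$
Then $\langle G_j:j\in I\rangle\in M$, and:
\begin{enumerate}
\item [$(*)$] For every $\delta<\mu$, almost all $j$ satisfy $f(\eta)\leq G_j(\eta)$ for all $\eta<\delta$.
\end{enumerate}

Take $\langle c_j:j\in I\rangle\in M$ from Lemma \ref{colour}, with $\rho=\nu^+$. For $f'\in{}^\mu\nu$ let $\varphi_j(f')=c_j(\eta)$, where $\eta$ is the first ordinal with $f'(\eta)>G_j(\eta)$. If there is no such ordinal let $\varphi_j(f')=0$. By $(\oplus)$ there are $X\in U\cap M$ and $\varepsilon<2$ such that $f$ belongs to
$$
\mathcal{C}=\{f'\in{}^\mu\nu:(\forall j\in X)\,\varphi_j(f')=\varepsilon\}.
$$
Notice that $\mathcal{C}\in M$. For $s\in{}^{<\mu}\nu$ let $W(s)=\{f'(\lh(s)):s\subseteq f'\in\mathcal{C}\}$. Let $P(s)=\sup W(s)$ if $W(s)$ is bounded in $\nu$, and $P(s)=0$ otherwise. Then $P\in M$, and $f(\eta)\leq P(f\restriction\eta)$ for every $\eta$ outside
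$$
Z=\{\eta<\mu:W(f\restriction\eta)\text{ is unbounded in }\nu\}.
$$

It suffices to show that $Z$ is bounded in $\mu$. If not, let $\delta$ be given by Lemma \ref{colour}. Choose $j\in X$ such that $G_j$ bounds $f$ on $\delta$ and $c_j$ takes both values on $Z\cap\delta$. Pick $\eta\in Z\cap\delta$ with $c_j(\eta)\neq\varepsilon$. Since $\eta\in Z$, there is $f'\in\mathcal{C}$ which extends $f\restriction\eta$ and satisfies $f'(\eta)>G_j(\eta)$. The first place at which $f'$ exceeds $G_j$ is then exactly $\eta$. So $\varphi_j(f')=c_j(\eta)\neq\varepsilon$, contradicting $f'\in\mathcal{C}$.

\qedref{predict}

The same colourings deal with ultrafilters on $\nu$ itself.

\begin{claim}
\label{succ} The case of a successor. \newline
Suppose that $\nu=\rho^+$ and $U\in M$ is a uniform ultrafilter on $\nu$. \newline
\Then\ $\ch(U)>\theta$.
\end{claim}

\pf
Assume that $\ch(U)\leq\theta$.

\emph{Stage A}: $U$ is $(\rho,\nu)$-regular.

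All clubs of $\nu$ in this stage contain $0$. For a club $C$ let $h_C(\alpha)=\max(C\cap(\alpha+1))$. Suppose first that for every club $C$ there is a club $D$ with $h_C^{-1}[D]\notin U$. Then we can choose a decreasing sequence of clubs $\langle C_i:i<\nu\rangle$ such that
$$
Y_i=\{\alpha<\nu:h_{C_i}(\alpha)\notin C_{i+1}\}\in U
$$
for every $i$. For fixed $\alpha$ the ordinals $h_{C_i}(\alpha)$ do not increase with $i$, and they drop at $i+1$ if $\alpha\in Y_i$. So each $\alpha$ lies in finitely many $Y_i$, and $U$ is even $(\aleph_0,\nu)$-regular.

Otherwise, fix $C$ such that $h_C^{-1}[D]\in U$ for every club $D$. For $X\in U\cap M$ the set $h_C[X]$ is unbounded in $\nu$; let $g_X(\alpha)$ be its least member above $\alpha$. If $D$ is the club of closure points of a function $f:\nu\rightarrow\nu$ and $X\subseteq h_C^{-1}[D]$, then $f(\alpha)<g_X(\alpha)$ for every $\alpha$. Thus at most $\theta$ functions dominate ${}^\nu\nu$.

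Fix an injection $e:T\rightarrow\nu$, and consider the functions $\alpha\mapsto e(y\restriction\alpha)$ for $y\in[T]$. Any two of them differ at all sufficiently large $\alpha$, and more than $\theta$ of them lie below a single $g:\nu\rightarrow\nu$. Composing with injections of each $g(\alpha)$ into $\rho$, we get $\nu^+$ functions from $\nu$ to $\rho$, any two of which differ at all sufficiently large $\alpha$.

These functions are linearly ordered modulo $U$. In a linear order of size $\nu^+$ some element has at least $\nu$ predecessors. So let $f^*$ be one of the functions, with distinct predecessors $f_i$ for $i<\nu$, and put
$$
a_\alpha=\{i<\nu:f_i(\alpha)<f^*(\alpha)\text{ and }(\forall i'<i)\,f_{i'}(\alpha)\neq f_i(\alpha)\}.
$$
Then $|a_\alpha|\leq|f^*(\alpha)|<\rho$. For each $i$ the first condition holds for almost all $\alpha$, and the second for all sufficiently large $\alpha$. So $\langle a_\alpha:\alpha<\nu\rangle$ is a witness.

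\emph{Stage B}: Every $y\in[T]$ belongs to $M$.

Choose in $M$ a witness $\langle a_\alpha:\alpha<\nu\rangle$, an enumeration $\langle t_\zeta:\zeta<\nu\rangle$ of $T$, and colourings $\langle c_\alpha:\alpha<\nu\rangle$ as in Lemma \ref{colour}. Let $T_\alpha=\{t_\zeta:\zeta\in a_\alpha\}$. For $y'\in[T]$ let $\eta_\alpha(y')$ be the least $\eta$ such that no member of $T_\alpha$ includes $y'\restriction(\eta+1)$. It exists, since the lengths of the members of $T_\alpha$ are bounded in $\nu$.

Let $y\in[T]$. By $(\oplus)$ there are $X\in U\cap M$ and $\varepsilon<2$ such that $y$ belongs to
$$
\mathcal{C}=\{y'\in[T]:(\forall\alpha\in X)\,c_\alpha(\eta_\alpha(y'))=\varepsilon\},
$$
and again $\mathcal{C}\in M$. Let $Z=\{\Delta(y,y'):y'\in\mathcal{C},\ y'\neq y\}$.

Suppose that $Z$ is unbounded in $\nu$, and let $\delta$ be given by Lemma \ref{colour}. Choose $\alpha\in X$ such that $y\restriction\delta\in T_\alpha$ and $c_\alpha$ takes each value $\rho$ times on $Z\cap\delta$. As $|T_\alpha|<\rho$, there is $\eta\in Z\cap\delta$ with $c_\alpha(\eta)\neq\varepsilon$ which is not of the form $\Delta(y,t)$ for $t\in T_\alpha$. Take $y'\in\mathcal{C}$ with $\Delta(y,y')=\eta$. Then $y'\restriction\eta\subseteq y\restriction\delta\in T_\alpha$, while no member of $T_\alpha$ includes $y'\restriction(\eta+1)$. So $\eta_\alpha(y')=\eta$, contradicting $y'\in\mathcal{C}$.

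Therefore $Z\subseteq\delta$ for some $\delta<\nu$, and $y$ is the only member of $\mathcal{C}$ which extends $y\restriction\delta$. Since $T\subseteq M$, we get $y\in M$.

Stage B contradicts $|[T]|>\theta=|M|$.

\qedref{succ}

\section{The ultrafilter number}

We now put the claims together.

\begin{theorem}
\label{mt} Where the ultrafilter number can be small. \newline
Assume that:
\begin{enumerate}
\item [$(\alpha)$] $\kappa$ is an infinite cardinal,
\item [$(\beta)$] $\theta$ is $\kappa$-covering,
\item [$(\gamma)$] $\uu_\kappa\leq\theta<2^\kappa$,
\item [$(\delta)$] $\nu$ is the least cardinal with $2^\nu>\theta$.
\end{enumerate}
\Then\ $\nu$ is $\aleph_0$ or weakly inaccessible, and $\kappa\in\{\nu,\nu^+\}$. \newline
Consequently, if $\kappa$ is not exceptional then $2^\kappa$ is the least $\kappa$-covering cardinal which is at least $\uu_\kappa$.
\end{theorem}

\pf
Let $U$ and $\mathcal{A}$ exemplify $\uu_\kappa\leq\theta$. By $(\beta)$ there is a cofinal family $\mathcal{D}\subseteq[\kappa]^{<\kappa}$ of size at most $\theta$. The sets $A\setminus D$, for $A\in\mathcal{A}$ and $D\in\mathcal{D}$, show that $\ch(U)\leq\theta$. By Lemma \ref{setup}, $\nu$ is regular. Choose $T$ and $M$ as in that lemma, with $U\in M$.

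\emph{Stage A}: $\kappa\leq\nu^+$.

Otherwise $\nu^{++}\leq\kappa$. By Claim \ref{reg}, $U$ is $(\nu,\nu^{++})$-regular. By Claim \ref{predict}, every function from $\nu^{++}$ to $\nu$ is predictable. This contradicts Claim \ref{evade}.

\emph{Stage B}: $\nu$ is not a successor cardinal.

By Claim \ref{succ} it is enough to find in $M$ a uniform ultrafilter on $\nu$ of character at most $\theta$. If $\kappa=\nu$, take $U$.

If $\kappa=\nu^+$, then $U$ is $(\nu,\nu^+)$-regular by Claim \ref{reg}. Take a witness $\langle a_\alpha:\alpha<\kappa\rangle\in M$, let $\pi(\alpha)=\sup(a_\alpha\cap\nu)<\nu$, and let $U'=\{B\subseteq\nu:\pi^{-1}[B]\in U\}$. This ultrafilter belongs to $M$. It contains every end segment of $\nu$, so it is uniform. It is generated by the $\pi$-images of generators of $U$, so $\ch(U')\leq\theta$.

The last sentence of the theorem follows, since $2^\kappa$ is $\kappa$-covering and $\uu_\kappa\leq2^\kappa$.

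\qedref{mt}

The first corollary concerns Kunen's problem at the cardinals $\aleph_n$.

\begin{corollary}
\label{alephn} Below $\aleph_\omega$. \newline
Let $2\leq n<\omega$. \newline
\Then\ $\uu_{\aleph_n}\geq\min\{2^{\aleph_n},\aleph_\omega\}$. In particular, $\uu_{\aleph_n}=\aleph_{n+1}$ iff $2^{\aleph_n}=\aleph_{n+1}$, and $\uu_{\aleph_n}=2^{\aleph_n}$ if $\aleph_\omega$ is a strong limit.
\end{corollary}

\pf
If $\uu_{\aleph_n}<\aleph_\omega$, then $\uu_{\aleph_n}$ is $\aleph_n$-covering.

\qedref{alephn}

Next, consider the statement
\begin{enumerate}
\item [$(\dagger)$] $\cf([\theta]^\sigma)\leq\theta$ for all infinite cardinals $\sigma,\theta$ with $\sigma<\cf(\theta)$.
\end{enumerate}
It holds in every ccc extension of a model of GCH. It also holds if there is no inner model with a measurable cardinal. In that case, by Dodd and Jensen \cite{DJ}, every uncountable set of ordinals is included in a set of the same size from the core model, which satisfies GCH.

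\begin{corollary}
\label{large} The need for large cardinals. \newline
Suppose that $\kappa$ is not exceptional and $(\dagger)$ holds. \newline
\Then\ $2^\kappa=\uu_\kappa$ if $\cf(\uu_\kappa)>\kappa$, and $2^\kappa=\uu_\kappa^+$ otherwise. \newline
Hence, if $\uu_\kappa=\kappa^+<2^\kappa$ for some $\kappa$ which is not exceptional (for instance, any singular $\kappa$), then there is an inner model with a measurable cardinal.
\end{corollary}

\pf
Under $(\dagger)$ every cardinal of cofinality greater than $\kappa$ is $\kappa$-covering. So Theorem \ref{mt} gives $2^\kappa=\uu_\kappa$ in the first case and $2^\kappa\leq\uu_\kappa^+$ in the second. In the second case $2^\kappa\neq\uu_\kappa$, since $\cf(2^\kappa)>\kappa$.

\qedref{large}

The second alternative does occur at $\kappa=\aleph_{\omega+1}$. It holds in the model of \cite{RS}, which can be obtained by adding Cohen reals to a model of GCH; see \cite{Us}. Without $(\dagger)$, pcf theory still bounds the gap.

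\begin{corollary}
\label{omega4} A bound with no strong limit assumption. \newline
Suppose that $\kappa\geq\aleph_2$ and $\uu_\kappa\leq\aleph_{\omega+1}$. \newline
\Then\ $2^\kappa\leq\cf([\aleph_\omega]^{\aleph_0})<\aleph_{\omega_4}$. In particular, $\uu_{\aleph_\omega}=\aleph_{\omega+1}$ implies $2^{\aleph_\omega}=\cf([\aleph_\omega]^{\aleph_0})$.
\end{corollary}

\pf
Notice that $\kappa\leq\aleph_\omega$. Let $A=\{\aleph_n:0<n<\omega\}$ and $\theta=\max\pcf(A)\geq\aleph_{\omega+1}$. We use the following theorems of Shelah, see \cite{Sh} and \cite{AM}.
\begin{enumerate}
\item [(i)] $\theta=\cf([\aleph_\omega]^{\aleph_0})<\aleph_{\omega_4}$, and $\pcf(A)$ is the set of all regular cardinals in $[\aleph_1,\theta]$.
\item [(ii)] If $B\subseteq\pcf(A)$ and $|B|<\min(B)$, then $\pcf(B)\subseteq\pcf(A)$.
\item [(iii)] If $\mu$ is singular, $\aleph_0\leq\sigma<\mu$, and the set $B$ of regular cardinals in $(\sigma,\mu)$ has size at most $\sigma$, then $\cf([\mu]^\sigma)=\max\pcf(B)$.
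\end{enumerate}
By Theorem \ref{mt} it suffices to show that $\theta$ is $\aleph_\omega$-covering.

Let $\aleph_3\leq\sigma\leq\aleph_\omega$. We check that $\cf([\mu]^\sigma)\leq\theta$ by induction on the cardinals $\mu\in[\sigma,\theta]$. At successors use $\cf([\mu^+]^\sigma)\leq\mu^+\cdot\cf([\mu]^\sigma)$. By (i) there are at most $\aleph_3$ cardinals below $\theta$. So a limit cardinal $\mu\in(\sigma,\theta]$ is singular, and (ii) and (iii) apply to it. Finally, for $\sigma<\aleph_3$ we have $\cf([\theta]^\sigma)\leq\cf([\theta]^{\aleph_3})\cdot\aleph_3\leq\theta$.

\qedref{omega4}

Claim \ref{evade} also bears on domination. Let $\cf({}^\kappa\omega)$ be the cofinality of ${}^\kappa\omega$ under the pointwise order. Jech and Prikry \cite{JP} asked whether it can be less than $2^\kappa$ for $\kappa=\aleph_1$; for general $\kappa$ see \cite{Br}. It equals $2^\kappa$ if $\kappa^{\aleph_0}=\kappa$, see \cite{Ha}. For this invariant there are no exceptional cardinals above $\aleph_1$.

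\begin{corollary}
\label{dom} Dominating families. \newline
Suppose that $\kappa\geq\aleph_2$. \newline
\Then\ $2^\kappa$ is the least $\kappa$-covering cardinal which is at least $\cf({}^\kappa\omega)$.
\end{corollary}

\pf
Assume that $\theta$ is $\kappa$-covering and $\cf({}^\kappa\omega)\leq\theta<2^\kappa$. Let $\nu,T,M$ be as in Lemma \ref{setup}. If $\nu=\aleph_0$, then every $f:\omega_2\rightarrow\omega$ is bounded by a function in $M$. Hence it is predictable, contradicting Claim \ref{evade}. So $\nu$ is regular and uncountable.

For every infinite set $S$ there are $|S|$ functions from $S$ to $\omega$ such that each infinite subset of $S$ has unbounded image under one of them. We prove this by induction on $|S|$, the countable case being clear. If $S$ is an uncountable cardinal, collect such families for all infinite ordinals $\gamma<S$, extending the functions by zero. If $\cf(S)=\omega$, add one nondecreasing unbounded function from $S$ to $\omega$.

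Let $\langle\psi_i:i<\nu\rangle$ be such a family for $S=T$. For $y\in[T]$ define $F_y:\nu\times\nu\rightarrow\omega$ by $F_y(i,\xi)=\psi_i(y\restriction\xi)$. Since $|[T]|>\theta$, there are distinct $y_n\in[T]$, for $n<\omega$, such that the functions $F_{y_n}$ have a common bound. For some $\xi<\nu$ the nodes $y_n\restriction\xi$ are distinct. Every $\psi_i$ is bounded on these nodes, a contradiction.

\qedref{dom}

By Theorem \ref{mt}, a model of $\uu_{\aleph_2}<2^{\aleph_2}$ must contain a singular cardinal $\mu\leq\uu_{\aleph_2}$ with $\cf([\mu]^{\aleph_2})>\uu_{\aleph_2}$. We have not excluded this possibility, nor have we shown that the successors of inaccessible cardinals are true exceptions.

\begin{question}
\label{qq}
Does ZFC prove that $\uu_{\aleph_2}=2^{\aleph_2}$? Is it consistent that $\nu$ is strongly inaccessible and $\uu_{\nu^+}=\nu^{++}<2^\nu$?
\end{question}

\end{document}
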